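# Pseudospectral Shattering with O(log n) Random Bits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fast, provably accurate eigensolvers for nonnormal matrices and pencils begin by adding random noise to the input. We show that the noise can be drawn from a fixed, explicit list of $\mathrm{poly}(n)$ matrices that depends only on the dimension. For every $A$ with $\|A\|\le1$ and every $\gamma\in(0,1]$, almost all members $G$ of the list give $A+\gamma G$ an eigenvector condition number at most $\mathrm{poly}(n)/\gamma$ and eigenvalue gaps at least $\gamma/\mathrm{poly}(n)$. Thus $O(\log n)$ random bits suffice for pseudospectral shattering, however small the perturbation. The order of the number of bits and both powers of $\gamma$ are optimal. The same list regularizes every square pencil, including singular ones, and extracts bases of deflating subspaces from their projectors. In an appendix, we deduce that well-conditioned diagonalization with inverse-polynomial backward error is in deterministic $\mathsf{NC}^2$.

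**Keywords:** Matrix pencil, pseudospectral shattering, derandomization, deflating subspaces, eigenvector condition number

**MSC Class:** 65F15, 15A22, 68W20

## 1 Introduction

We consider the task of making a pencil $(A,B)\in\mathbb C^{n\times n}\times\mathbb C^{n\times n}$ easy to diagonalize by perturbing it slightly. Suppose that $B$ is invertible and that the eigenvalues $\lambda_1,\dots,\lambda_n$ are distinct, with unit right and left eigenvectors $v_i$ and $u_i$. The relevant quantities are

$$\mathrm{gap}=\min_{i\ne k}|\lambda_i-\lambda_k|\qquad\text{and}\qquad \kappa_V=\kappa_2\big([v_1\ \cdots\ v_n]\big).$$

When $\kappa_V$ and $1/\mathrm{gap}$ are polynomially bounded, so are all right spectral projectors, and a pseudospectrum of polynomially small level splits into $n$ components. This is *pseudospectral shattering* [3].

### 1.1 Motivation

Demmel, Dumitriu, and Schneider [10] give inverse-free iterations for the projectors onto deflating subspaces. These are fast when a pseudospectrum stays away from the dividing curve. To obtain an eigensolver for arbitrary inputs, they first add Gaussian noise, as in [3, 11]. They use further random matrices to turn projectors into bases.

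How much of this randomness is needed has been asked repeatedly; see [4, Section 5], [3, Section 6], and [2, Problem 3.1]. We study the version of the question in which the perturbation may not depend on the input.

> **Problem Statement.** Given only $n$, construct a short list of matrices such that, for every input and every noise level $\gamma$, adding $\gamma$ times a typical member shatters the pseudospectrum.

Three lines of work are closest to ours.

- Shah, Srivastava, and Zeng [19] obtain polynomial shattering from $n^{1+\alpha}$ random entries, for fixed $\alpha>0$.
- Chenakkod, Dereziński, Dong, and Rudelson [6] control the least singular value, with the Gaussian dependence on $n$, using $O(n\log n)$ random bits. Like [19], this corresponds to a list of exponential length.
- Colbrook [7] recently gave a deterministic shattering algorithm. It takes $O(n^3\,\mathrm{polylog}(n/\gamma))$ exact real operations and achieves $\kappa_V/\mathrm{gap}=O((n/\gamma)^{20/3})$. Its perturbation is computed from $A$ by a sequence of adaptive updates.

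Our main result is a list of polynomial length.

**Theorem 1.1.** *There is an absolute constant $c$ and, for every $n\ge2$, a list $\mathcal G_n$ of at most $n^c$ matrices in $\mathbb C^{n\times n}$, each of norm at most one, with the following property. For all $A,B\in\mathbb C^{n\times n}$ with $B$ invertible and all $\gamma>0$, at least a $1-1/n$ fraction of the members $G\in\mathcal G_n$ satisfy both:*

1. *$\sigma_{\min}(A+\gamma G)\ge\gamma n^{-c}$;*
2. *the pencil $(A+\gamma G,B)$ has $n$ distinct eigenvalues, and*
$$|\lambda_i-\lambda_k|\;|u_i^HBv_i|\ \ge\ \gamma n^{-c}\qquad\text{for all } i\ne k. \tag{1.1}$$

*The entries of these matrices have dyadic real and imaginary parts with $O(\log n)$ bits. The list can be printed deterministically using $O(\log n)$ work space.*

Inequality (1.1) controls gaps and conditioning together.

**Corollary 1.2.** *Let $\|A\|,\|B\|\le1$ and $0<\gamma\le1$.*

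1. *For at least a $1-1/n$ fraction of $G\in\mathcal G_n$, the matrix $A+\gamma G$ satisfies*
$$\mathrm{gap}\ge\gamma n^{-c},\qquad \kappa_V\le 4n^{c+1}/\gamma .$$
*For $\epsilon=\gamma n^{-c-1}/3$, its $\epsilon$-pseudospectrum lies in $n$ disjoint discs, one around each eigenvalue.*
2. *For at least a $1-2/n$ fraction of pairs $G,G'\in\mathcal G_n$, the pencil $(A+\gamma G,B+\gamma G')$ has $n$ distinct eigenvalues of modulus at most $2n^c/\gamma$, and*
$$\mathrm{gap}\ge\gamma n^{-c}/2,\qquad \kappa_V\le 8n^{2c+1}/\gamma^2 .$$
*Here $(A,B)$ need not be regular.*

*Proof.* For part 1, apply the theorem to $(A,I)$ and put $\kappa_i=|u_i^Hv_i|^{-1}\ge1$. By (1.1),
$$\gamma n^{-c}\kappa_i\le|\lambda_i-\lambda_k|\le4 .$$
The matrix $V=[v_1\ \cdots\ v_n]$ has unit columns, and the rows of $V^{-1}$ have norms $\kappa_i$. This gives both bounds. The resolvent has norm at most $\sum_i\kappa_i/|z-\lambda_i|$. The pseudospectrum therefore lies in the discs of radius $n\epsilon\kappa_i\le\min_{k\neq i}|\lambda_i-\lambda_k|/3$ about the $\lambda_i$.

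For part 2, put $\widetilde B=B+\gamma G'$. Theorem 1.1(1) gives $\sigma_{\min}(\widetilde B)\ge\gamma n^{-c}$, which bounds the eigenvalues. Now apply (1.1) to $(A,\widetilde B)$. The claims follow because $\|\widetilde B\|\le2$ and the rows of $V^{-1}$ are $u_i^H\widetilde B/(u_i^H\widetilde Bv_i)$. ∎

**Remark 1.3.** No list with at most $n/2$ members can work, even if only one member is required to succeed. Take $\gamma=1/n$, and let $A$ agree with $-\gamma G_a$ in columns $2a-1$ and $2a$, with any other columns zero. Then every $A+\gamma G_a$ has a multiple eigenvalue at zero. Hence $\Theta(\log n)$ is the optimal number of random bits.

The power of $\gamma$ in the matrix gap bound is optimal, as $A=0$ shows. The bound $\kappa_V=O_n(1/\gamma)$ is Davies' conjecture [9], proved with Gaussian noise in [4]. Jordan blocks show that no smaller power works for all $n$.

Our exponent $c$ is very large. We do not claim a practical perturbation or a faster sequential eigensolver.

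### 1.2 High-Level Strategy

The main difficulty is to lift the small singular values of an unknown matrix $M$. We do this in $O(\log n)$ steps. A step compresses the near-kernels of the current matrix by a sketch $S$ and adds $\tau S^\top ZS$. The "core" $Z$ acts on a space comparable in size to the near-kernels, so it needs only $O(1)$ bits. A successful step divides the number of small singular values by a constant, and it lowers the threshold for "small" by a constant factor.

A fresh sketch at every step would cost $O(\log^2n)$ bits in total. Instead, we factor the sketch at time $t$ as $F_1F_2F_4\cdots$ and build $F_\ell$ from the bits drawn between times $t-2\ell$ and $t-\ell$. Each bit is then used many times, and $F_\ell$ is correlated with the current matrix. It is, however, independent of the matrix at time $t-2\ell$. We prove that this older matrix already locates the current near-kernels, up to errors that are exponentially small in $\ell$, both in norm and in relative rank.

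To pass from one matrix to all shifts $A-zB$, we discretize the *graphs* of the matrices $(A-zB)/\gamma$. Graphs are the matrix relations of Benner and Byers [5] that underlie [10]. They admit a net whose size does not depend on $A$, $B$, or $\gamma$. A perturbation of bounded rank then separates the eigenvalues.

Composing sketches of decreasing dimension is a familiar technique [15]. Running the stages in an overlapping fashion was suggested by the sorting network of Ajtai, Komlós, and Szemerédi [1]. Other borrowed ideas are credited where they are used.

### 1.3 Contributions

Table 1 places the result among earlier ones. The remaining sections are organized as follows.

- Section 2 states three building blocks whose seed lengths do not depend on the ambient dimension.
- Section 3 constructs and analyzes the multiscale perturbation. This is the main new argument.
- Section 4 proves Theorem 1.1 and applies it to deflating subspaces.
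- Appendix A gives the parallel diagonalization algorithm, and Appendix B proves the lemmas of Section 2.

| Perturbation | Randomness | Independent of $A$ | Controls |
|---|---|---|---|
| Gaussian [3, 4, 11] | $\Theta(n^2)$ entries | yes | $\sigma_{\min}$, gap, $\kappa_V$ |
| Sparse [19] | $n^{1+\alpha}$ entries | yes | $\sigma_{\min}$, gap, $\kappa_V$ |
| Linear space [6] | $O(n\log n)$ bits | yes | $\sigma_{\min}$ |
| Adaptive [7] | none | no | gap, $\kappa_V$ |
| Theorem 1.1 | $O(\log n)$ bits | yes | $\sigma_{\min}$, gap, $\kappa_V$ |

*Table 1: Perturbations with polynomial regularization guarantees.*

### 1.4 Notation and Conventions

We write $\|\cdot\|$ and $\|\cdot\|_F$ for the spectral and Frobenius norms, and $X^\top$ and $X^H$ for the transpose and the conjugate transpose. The stack of $X$ on top of $Y$ is $[X;Y]$. The number of singular values of $X$ that are at most $\eta$ is $\nu(X,\eta)$. Implied constants, including those in $\mathrm{poly}(n)$, are absolute unless a subscript says otherwise.

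For real $k\ge0$, let
$$\|X\|_{(k)}=\min\{\|X-Y\|:\operatorname{rank}Y\le k\}.$$
Thus $\|X\|_{(k)}\le a$ exactly when $\|Xv\|\le a\|v\|$ on a subspace of codimension at most $k$. We use freely that
$$\|X+Y\|_{(k+k')}\le\|X\|_{(k)}+\|Y\|_{(k')},\qquad \|XY\|_{(k+k')}\le\|X\|_{(k)}\|Y\|_{(k')}.$$
Finally, $\widehat X=X\oplus X$, and for square $X$ we set $\mathsf H(X)=\begin{pmatrix}0&X\\X^H&0\end{pmatrix}$.

## 2 Building Blocks

We start with a quantum expander made of signed permutations. It is a variant of the constructions in [12, 13].

**Lemma 2.1 (Mixer).** *Let $N$ be a power of four and $0<\lambda\le1/2$. There is a random $N\times N$ signed permutation matrix $U$, generated from $O(\log(1/\lambda))$ bits, such that for every $Y\in\mathbb C^{N\times N}$,*
$$\Big\|\mathbb E\,UYU^\top-\frac{\operatorname{tr}Y}{N}I\Big\|_F\le\lambda\|Y\|_F .$$

The second block embeds almost all of a given subspace. Its failure exponent $p$ can be raised without changing any other exponent in the statement.

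**Lemma 2.2 (Compressor).** *Fix an integer $p\ge1$. Let $\kappa\ge1$ and $x$ be powers of four, with $x$ sufficiently large in terms of $p$. There is a random real matrix $F$ of size $\kappa x^{30}\times\kappa x^{60}$, generated from $O_p(\log x)$ bits, with $\|F\|\le x^{34}$ and the following property. For every subspace $\mathcal X$ of dimension at most $\kappa x^{10}$, with probability at least $1-x^{-p}$,*
$$(1-1/x)\|v\|\le\|Fv\|\le(1+1/x)\|v\| \tag{2.1}$$
*on a subspace of codimension at most $\kappa x^{-5}$ in $\mathcal X$.*

The third block lifts all but a small fraction of the singular values of any matrix. We state it in the form needed for the Woodbury identity. For invertible $\Theta$, note that $(I+\Theta Z)^{-1}\Theta=(\Theta^{-1}+Z)^{-1}$.

**Lemma 2.3 (Core).** *There is an absolute integer $C_0$ with the following property. Let $y$ be a sufficiently large power of two, and let $N\ge y^{C_0}$ be a power of four. There is a random $Z\in\mathbb C^{N\times N}$ with $\|Z\|\le1$, generated from $O_y(1)$ bits, such that for every $\Theta\in\mathbb C^{N\times N}$,*
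$$\mathbb P\Big[I+\Theta Z\text{ is invertible and }\|(I+\Theta Z)^{-1}\Theta\|_{(N/y)}>y^{C_0}\Big]\le e^{-y}.$$

The proofs are deferred to Appendix B.

## 3 The Multiscale Perturbation

This section proves the following bound. The exponent $3$ matters because we will later take a union bound over a two-dimensional set of shifts.

**Theorem 3.1.** *There are absolute constants $k_0,c_0$ with the following property. For $n\ge2$ and $0<\epsilon\le1/2$, there is a random $G\in\mathbb C^{n\times n}$ with $\|G\|\le1$, generated from $O(\log(n/\epsilon))$ bits, such that for every $M\in\mathbb C^{n\times n}$,*
$$\mathbb P\big[\nu(M+G,\ \epsilon n^{-c_0})>k_0\big]\le\epsilon^3 .$$

### 3.1 Construction

Set
$$C_1=13000+70C_0,\qquad p=720C_1+5,\qquad j_0=33C_0 .$$
Then fix a sufficiently large power of four $r$, and put $K=r^{C_1}$ and $k_0=r^{j_0}$. All of these are absolute constants.

A *scale* is one of the numbers $1,2,4,\dots$. Let $L$ be the least scale with $r^L\ge n$, and let $Q$ be the least integer with $K^{-80Q}\le2^{-L}\epsilon$. Put $T=40Q+L+41$.

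A *site* is a pair $(t,j)$, consisting of a time $1\le t\le T$ and a level $j_0\le j\le j_0+L$, such that $40$ divides $t+j$. Its weight is
$$\tau_{t,j}=K^{-t-(t+j)/40}.$$

> **Algorithm 1: Multiscale Perturbation**
>
> **Input:** $n$ and $\epsilon$.
>
> 1. Draw independent uniform bit strings $\omega_t$ for $-2L<t\le T$, each of a sufficiently large constant length.
> 2. For every site $(t,j)$ and scale $\ell\le L$, let $F_{t,j,\ell}$ be the compressor with $\kappa=r^j$ and $x=r^\ell$. Generate it from the strings $\omega_s$ with $t-2\ell<s\le t-\ell$.
> 3. Set $S_{t,j}=F_{t,j,1}F_{t,j,2}F_{t,j,4}\cdots F_{t,j,L}\,\iota$, where $\iota:\mathbb C^n\to\mathbb C^{r^{j+60L}}$ pads with zeros.
> 4. Let $Z_{t,j}$ be the core with $N=r^{j+30}$ and $y=r^{33}$, generated from $\omega_t$.
> 5. Set $E_{t,j}=\tau_{t,j}S_{t,j}^\top Z_{t,j}S_{t,j}$.
> 6. **Return** $G=r^{-136L}\sum_{(t,j)}E_{t,j}$.

The algorithm uses $O(T+L)=O(\log(n/\epsilon))$ bits. Since $\|S_{t,j}\|\le r^{68L}$ and $\sum\tau_{t,j}\le1$, we have $\|G\|\le1$.

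Because $r^{136L}\le\mathrm{poly}(n)$, we may rescale $M$ and study
$$M_t=M+\sum_{(s,i):\,s\le t}E_{s,i},$$
where $M_t=M$ for $t\le0$. The matrix $M_t$ depends only on the strings $\omega_{\le t}$.

We may also assume that $M$ plus the sum of any subset of the $E_{s,i}$ is invertible, for every value of the bits. Such $M$ are dense, and passing to a nearby one costs only a factor of two in the final threshold.

### 3.2 Sketching Bounds

Fix a site $(s,i)$ and suppress it from the notation. For a scale $\ell\le L$, take the $\min(n,r^{i+9\ell})$ smallest singular values of $M_{s-2\ell}$, breaking ties by a fixed rule. Let $P_\ell$ be the orthogonal projector onto the joint span of the corresponding left and right singular vectors.

Define nested subspaces $\mathcal X_\ell$, with orthogonal projectors $\Pi_\ell$, by
$$\mathcal X_{2L}=\mathbb C^n,\qquad \mathcal X_\ell=\Pi_{2\ell}(\operatorname{range}P_\ell)\subseteq\mathcal X_{2\ell}.$$
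Then $\dim\mathcal X_\ell\le r^{i+10\ell}$. Comparing $v$ with $\Pi_{2\ell}P_\ell v$ and iterating gives
$$\|(I-\Pi_\ell)v\|\le\sum_{\ell\le m\le L}\|(I-P_m)v\|. \tag{3.1}$$
Here and in the rest of this section, $m$ ranges over scales.

Write $S^{(\ell)}=F_\ell F_{2\ell}\cdots F_L\,\iota$ and $S^{(2L)}=\iota$. We say that *stage $(s,i,\ell)$ fails* if the conclusion of Lemma 2.2 is false for $F_\ell$ and the subspace $S^{(2\ell)}\mathcal X_\ell$. This subspace is determined by $\omega_{\le s-2\ell}$. Hence failure is determined by $\omega_{\le s-\ell}$, and
$$\mathbb P\big[\text{stage }(s,i,\ell)\text{ fails}\ \big|\ \omega_{\le s-2\ell}\big]\le r^{-p\ell}. \tag{3.2}$$

**Lemma 3.2.** *Let $\ell$ be any scale, and suppose that no stage $(s,i,m)$ with $m\ge\ell$ fails. Put*
$$R(v)=\sum_{\ell\le m\le L}r^{68m}\|(I-\widehat P_m)v\|.$$
*On a subspace of $\mathbb C^{2n}$ of codimension at most $r^{i-4\ell}$,*
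$$\|\widehat Sv\|\le2r^{34(\ell-1)}\|v\|+R(v).$$
*If $\ell=1$, then also $\|\widehat Sv\|\ge\frac12\|v\|-R(v)$ on this subspace.*

*Proof.* If $\ell>L$, the claim follows from $\|S\|\le r^{34(2L-1)}$. Suppose $\ell\le L$, and work first in $\mathbb C^n$.

For $m\ge\ell$, let $\mathcal X'_m$ consist of the $v\in\mathcal X_m$ such that, for every scale $m'\in[m,L]$, the vector $S^{(2m')}v$ lies in the subspace on which (2.1) holds for $F_{m'}$. Its codimension in $\mathcal X_m$ is at most $2r^{i-5m}$, and $\mathcal X'_{2L}=\mathbb C^n$. For $v\in\mathcal X'_m$,
$$\tfrac12\|v\|\le\|S^{(m)}v\|\le2\|v\|,\qquad\text{so}\qquad\|Sv\|\le2r^{34(m-1)}\|v\| .$$

Now decompose an arbitrary $v$ as
$$v=\Pi_\ell v+\sum_{\ell\le m\le L}(\Pi_{2m}-\Pi_m)v .$$
Require that $\Pi_\ell v\in\mathcal X'_\ell$ and that $(\Pi_{2m}-\Pi_m)v\in\mathcal X'_{2m}$ for each $m$. This imposes at most $4r^{i-5\ell}$ linear conditions. Under them,
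$$\|S(\Pi_{2m}-\Pi_m)v\|\le2r^{68m-34}\|(I-\Pi_m)v\| .$$
Summing and using (3.1) proves both bounds for $S$. Applying them to the two components of a vector in $\mathbb C^{2n}$ proves them for $\widehat S$, with codimension at most $8r^{i-5\ell}\le r^{i-4\ell}$. ∎

### 3.3 Progress at a Regular Site

**Definition 3.3.** Let $(t,j)$ be a site and $\tau=\tau_{t,j}$. The site is *ready* if
$$\nu(M_T,\tau K^u)\le r^{j+u}\qquad\text{for all integers }u\ge0 .$$
It is *regular* if no stage $(s,i,\ell)$ with $|s-t|\le\ell$ and $|i-j|\le\ell$ fails, and
$$\big\|\tau S_{t,j}(M_{t-1}+E_{t,j})^{-1}S_{t,j}^\top\big\|_{(r^{j-3})}\le r^{33C_0}. \tag{3.3}$$

Readiness refers to the *final* matrix $M_T$, and so does the conclusion of the next proposition. As a result, an irregular site will only delay progress and cannot undo it.

**Proposition 3.4.** *If $(t,j)$ is ready and regular, then $\nu(M_T,\tau_{t,j}/K)\le r^{j-1}$.*

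This statement is deterministic. For the rest of the subsection, fix such a site and write
$$\tau=\tau_{t,j},\qquad \eta_\ell=\tau K^{6\ell},\qquad H_*=\mathsf H(M_T),\qquad \Phi(H,\eta)=(I+\mathrm iH/\eta)^{-1}.$$
For Hermitian $H$, the contraction $\Phi(H,\eta)$ is a soft projector onto the eigenvalues of modulus below $\eta$.

Let $\mathcal H_\ell$ be the set of matrices
$$H_*-\sum_{(s,i)\in\mathcal A}\mathsf H(E_{s,i}),$$
where $\mathcal A$ is any set of sites with $s>t-4\ell$. These sets increase with $\ell$. We will show that their members have nearly the same soft projector:
$$\|\Phi(H,\eta_\ell)-\Phi(H_*,\eta_\ell)\|_{(r^{j-3\ell})}\le K^{-\ell/2}\qquad\text{for all }H\in\mathcal H_\ell. \tag{N$_\ell$}$$

**Lemma 3.5.** *Let $\ell$ be any scale, and assume $(\mathrm N_m)$ for all $\ell\le m\le L$. Let $(s,i)$ be a site with $|s-t|,|i-j|\le\ell$. Let $H\in\mathcal H_\ell$ and $0<\eta\le\tau K^{5\ell}$, and put*
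$$|v|_*=\big(\|v\|^2+\|Hv\|^2/\eta^2\big)^{1/2}.$$
*On a subspace of codimension at most $5r^{j-3\ell}$, we have $\|\widehat S_{s,i}v\|\le r^{34\ell}|v|_*$. If $\ell=1$, then also $\|\widehat S_{s,i}v\|\ge\frac12\|v\|-K^{-1/4}|v|_*$ on this subspace.*

*Proof.* Fix $m\in[\ell,L]$ and let $H'=\mathsf H(M_{s-2m})$, which belongs to $\mathcal H_m$. The matrix $\Phi(H',\eta_m)$ has $2\nu(M_{s-2m},\eta_m)$ singular values that are at least $2^{-1/2}$. Since $2^{-1/2}-K^{-1/2}>5^{-1/2}$, the bound $(\mathrm N_m)$ and readiness give
$$\nu(M_{s-2m},\eta_m)\le\nu(M_T,2\eta_m)+r^{j-3m}\le2r^{j+7m}\le r^{i+9m}.$$
The range of $\widehat P_m$ therefore contains every eigenvector of $H'$ with eigenvalue in $[-\eta_m,\eta_m]$. It follows that
$$\|(I-\widehat P_m)v\|\le\sqrt2\,\|(I-\Phi(H',\eta_m))v\| .$$

Apply $(\mathrm N_m)$ to both $H'$ and $H$. On a subspace of codimension at most $2r^{j-3m}$, the right side is at most
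$$\sqrt2\big(\|Hv\|/\eta_m+2K^{-m/2}\|v\|\big)\le5K^{-m/2}|v|_* .$$
On the intersection of these subspaces, $R(v)\le K^{-1/4}|v|_*$. By regularity Lemma 3.2 applies, and it gives both bounds. The total codimension is at most $r^{i-4\ell}+4r^{j-3\ell}\le5r^{j-3\ell}$. ∎

We have $\mathsf H(E_{s,i})=\tau_{s,i}\widehat S_{s,i}^\top\mathsf H(Z_{s,i})\widehat S_{s,i}$ and $|v|_*=\|(I\pm\mathrm iH/\eta)v\|$. Under the hypotheses of Lemma 3.5, applying it to $H$ and to $H_*$ thus yields
$$\big\|\eta^{-1}\Phi(H,\eta)\,\mathsf H(E_{s,i})\,\Phi(H_*,\eta)\big\|_{(10r^{j-3\ell})}\le r^{68\ell}\,\tau_{s,i}/\eta. \tag{3.4}$$
This bound does not involve $n$, although $\|S_{s,i}\|$ may be polynomially large.

**Lemma 3.6.** *The bound $(\mathrm N_\ell)$ holds for every scale $\ell\le L$. Moreover, $H_1=\mathsf H(M_{t-1}+E_{t,j})$ satisfies*
$$\|\Phi(H_1,\tau)-\Phi(H_*,\tau)\|_{(r^{j-3})}\le K^{-1/2}. \tag{3.5}$$

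*Proof.* We use downward induction on $\ell$. Assume $(\mathrm N_m)$ for $\ell<m\le L$; for $\ell=L$ there is nothing to assume. Let $H\in\mathcal H_\ell$ correspond to the set $\mathcal A$. The resolvent identity gives
$$\Phi(H,\eta)-\Phi(H_*,\eta)=\frac{\mathrm i}{\eta}\sum_{(s,i)\in\mathcal A}\Phi(H,\eta)\,\mathsf H(E_{s,i})\,\Phi(H_*,\eta). \tag{3.6}$$
Take $\eta=\eta_\ell$. Every site can be written as $(s,i)=(t+a,\ j-a+40b)$ with integers $a,b$, and then $\tau_{s,i}=\tau K^{-a-b}$. Sites in $\mathcal A$ have $a>-4\ell$. We split them into two groups.

*Sites with $b\le-\ell$ contribute little rank.* Each term has rank at most $2r^{i+30}$. These ranks sum to at most $8r^{j+30-36\ell}\le8r^{j-6\ell}$.

*Sites with $b>-\ell$ contribute little norm.* Put $w=a+b+5\ell\ge0$. At most $w+1$ sites share a value of $w$, and they satisfy
$$|s-t|,\ |i-j|\le44(\ell+w),\qquad \tau_{s,i}/\eta_\ell=K^{-\ell-w}.$$
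Choose a scale $\ell'$ with $44(\ell+w)\le\ell'<88(\ell+w)$. By the induction hypothesis, (3.4) is available at scale $\ell'$. After removing rank at most $10r^{j-132(\ell+w)}$, the term has norm at most $(r^{6000}/K)^{\ell+w}$.

Since $K\ge r^{13000}$, the norms sum to at most $K^{-\ell/2}$. The removed ranks from both groups sum to at most $r^{j-3\ell}$. This proves $(\mathrm N_\ell)$.

For (3.5), use (3.6) with $H=H_1$ and $\eta=\tau$. Now $a\ge0$ and $(a,b)\ne(0,0)$. The sites with $b\le-1$ have total rank at most $8r^{j-10}$. For the others, put $w=a+b\ge1$ and apply (3.4) at a scale in $[44w,88w)$. After removing rank at most $10r^{j-132w}$, each such term has norm at most $(r^{6000}/K)^w$. Summing gives (3.5). ∎

*Proof of Proposition 3.4.* Rescale so that $\tau=1$, and write $S=S_{t,j}$. Split the spectrum of $H_1$ by modulus, using the following spectral projectors:

- $J_0$ for $|\lambda|\le1$;
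- $J_1$ for $1<|\lambda|\le K^5$;
- $J_\ell$ for $K^{5\ell/2}<|\lambda|\le K^{5\ell}$, for each scale $\ell\ge2$.

Lemma 3.5 with $H=H_1$ and $\eta=K^{5\ell}$ gives $\|\widehat SJ_\ell\|_{(5r^{j-3\ell})}\le\sqrt2\,r^{34\ell}$ for every scale $\ell$. Therefore
$$\big\|\widehat SH_1^{-1}(I-J_0)\widehat S^\top\big\|_{(20r^{j-3})}\le2r^{68}+\sum_{\ell\ge2}2r^{68\ell}K^{-5\ell/2}\le3r^{68}.$$
By (3.3), $\|\widehat SH_1^{-1}\widehat S^\top\|_{(2r^{j-3})}\le r^{33C_0}$.

Write $H_1J_0=V\Lambda V^H$, where the columns of $V$ are an orthonormal eigenbasis of $\operatorname{range}J_0$, and put $Y=\widehat SV$. Subtracting the two preceding matrices gives
$$\|Y\Lambda^{-1}Y^H\|_{(22r^{j-3})}\le r^{33C_0}+3r^{68}.$$

The lower bound in Lemma 3.5, with $\ell=\eta=1$, gives $\|Yv\|\ge\|v\|/4$ on a subspace of codimension at most $5r^{j-3}$. A truncated pseudoinverse $Y^\dagger$ therefore satisfies $\|Y^\dagger\|\le4$ and $\operatorname{rank}(Y^\dagger Y-I)\le5r^{j-3}$. Hence
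$$\|\Lambda^{-1}\|_{(32r^{j-3})}\le16\big(r^{33C_0}+3r^{68}\big)<K^{1/2}/3 .$$
So at most $32r^{j-3}$ eigenvalues of $H_1$ have modulus at most $3K^{-1/2}$.

The singular values of $I-\Phi(H,1)$ are $|\lambda|/\sqrt{1+\lambda^2}$, as $\lambda$ runs over the eigenvalues of $H$. By (3.5), at most $33r^{j-3}$ singular values of $I-\Phi(H_*,1)$ are at most $K^{-1/2}$. In particular, $2\nu(M_T,1/K)\le33r^{j-3}\le r^{j-1}$. ∎

### 3.4 Probability Bound

*Proof of Theorem 3.1.* We define a walk on the sites. It starts at the site of level $j_0+L$ whose time lies in $[1,40]$. From $(t,j)$ it moves

- to $(t+1,j-1)$ if $(t,j)$ is regular, which divides the weight by $K$;
- to $(t+40,j)$ otherwise, which divides the weight by $K^{41}$.

The walk stops with *success* at a regular site of level $j_0$. It stops with *failure* at its $Q$-th irregular site. Our choice of $T$ keeps it within the range of sites.

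The first site is ready because $r^{j_0+L}\ge n$. Every later site is ready, by Proposition 3.4 and the monotonicity of $\nu$. On success, one more application of the proposition gives $\nu(M_T,\eta)\le k_0$ for
$$\eta=K^{-2T-j_0-L}\ge\epsilon/\mathrm{poly}(n).$$
It remains to bound the probability of failure.

For a site $(t,j)$ and a scale $\ell$, let $\mathcal B(t,j,\ell)$ be the event that some stage $(s,i,\ell)$ with $|s-t|,|i-j|\le\ell$ fails. For $\ell=1$, include also the event that (3.3) is false. A site is irregular exactly when one of these events occurs, and each is determined by $\omega_{\le t}$.

The matrix in (3.3) equals $(I+\Theta Z_{t,j})^{-1}\Theta$ by the Woodbury identity, where
$$\Theta=\tau_{t,j}S_{t,j}M_{t-1}^{-1}S_{t,j}^\top$$
depends only on $\omega_{\le t-1}$. Thus Lemma 2.3 and (3.2) give
$$\mathbb P\big[\mathcal B(t,j,\ell)\ \big|\ \omega_{\le t-3\ell}\big]\le\big((2\ell+1)^2+1\big)r^{-p\ell}\le r^{-(p-1)\ell}. \tag{3.7}$$

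There are at most $2^{L+Q}$ possible failing walks. Fix one, and suppose that it occurs. Select its last irregular site $(t,j)$, together with a scale $\ell_1$ for which $\mathcal B(t,j,\ell_1)$ holds. Next select the last irregular site with time at most $t-3\ell_1$, together with a scale $\ell_2$, and continue in this way.

The resulting time intervals, of lengths $3\ell_1,3\ell_2,\dots$, are disjoint and cover $Q$ distinct times. Hence $\sum_a\ell_a\ge Q/3$. The walk and the sequence $(\ell_a)$ determine the selected events. By successive conditioning in (3.7), they all occur with probability at most
$$\prod_ar^{-(p-1)\ell_a}\le r^{-(p-2)Q/3}\prod_ar^{-\ell_a}.$$
The products $\prod_a r^{-\ell_a}$ sum to at most one over all nonempty sequences of scales. Since $(p-2)/3=240C_1+1$, the failure probability is at most
$$2^{L+Q}r^{-Q}K^{-240Q}\le2^LK^{-240Q}\le\epsilon^3 .\qquad∎$$

## 4 From Singular Values to Shattering

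### 4.1 Technical Lemmas

The first lemma is the reason that our list does not depend on $\gamma$.

**Lemma 4.1.** *Let $W(z)$ be an $n\times n$ matrix that is affine in $z$. Let $E\in\mathbb C^{n\times n}$ and $C\in\mathbb C^{m\times n}$ be random matrices of norm at most one, and put $X(z)=[W(z)+E;\,C]$. For $0<\epsilon\le1/10$ and $k\ge0$,*
$$\mathbb P\big[\exists z\in\mathbb C:\ \nu(X(z),\epsilon)>k\big]\le O(n^8\epsilon^{-2})\,\sup_z\mathbb P\big[\nu(X(z),10\epsilon)>k\big].$$

*Proof.* The orthogonal projector onto the graph of $W=W(z)$ is
$$\Pi(z)=[I;W]\,(I+W^HW)^{-1}\,[I;W]^H .$$
Its $8n^2$ real coordinates lie in $[-1,1]$. Each is a ratio of polynomials of degree at most $2n$ in $(\operatorname{Re}z,\operatorname{Im}z)$, with positive denominator.

Comparing each coordinate with the multiples of $\epsilon/(3n)$ in $[-1,1]$ produces $s=O(n^3/\epsilon)$ polynomials. A family of $s$ real polynomials of degree at most $D$ in two variables has $O(s^2D^2)$ sign patterns, zeros included [18]. Choose one point for each pattern. We obtain $O(n^8\epsilon^{-2})$ points, and for every $z$ one of them, say $z_0$, satisfies $\|\Pi(z)-\Pi(z_0)\|\le\epsilon$.

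Define a linear map $x\mapsto x_0$ by
$$[x_0;W(z_0)x_0]=\Pi(z_0)\,[x;W(z)x].$$
If $\|X(z)x\|\le\epsilon\|x\|$, then $\|W(z)x\|\le1.1\|x\|$, so the two graph vectors differ by at most $2\epsilon\|x\|$. Thus $\|x_0\|\ge0.8\|x\|$ and $\|X(z_0)x_0\|\le7\epsilon\|x\|\le10\epsilon\|x_0\|$. This shows $\nu(X(z_0),10\epsilon)\ge\nu(X(z),\epsilon)$, and a union bound finishes the proof. ∎

Because $M$ is unrestricted in Theorem 3.1, the theorem also controls compressions of $G$. Let $U,V\in\mathbb C^{N\times k}$ have orthonormal columns, with orthonormal complements $U_\perp,V_\perp$. For $a\in\mathbb C^k$ and large $s$, put
$$x=Va-V_\perp(sI+U_\perp^HGV_\perp)^{-1}U_\perp^HGVa .$$
Then
$$\|x\|\ge\|a\|,\qquad \|(sU_\perp V_\perp^H+G)x\|\le\|U^HGVa\|+O(1/s)\|a\|. \tag{4.1}$$

**Lemma 4.2.** *There are absolute constants $m,c_1$, with $m$ a power of two, with the following property. For $0<\epsilon\le1/2$, there is a random $C\in\mathbb C^{m\times n}$ with $\|C\|\le1$, generated from $O(\log(n/\epsilon))$ bits, such that for every unit vector $v$,*
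$$\mathbb P\big[\|Cv\|\le\epsilon n^{-c_1}\big]\le\epsilon^{3k_0+3}.$$

*Proof.* Let $k=k_0+1$, and take $G$ from Theorem 3.1 in dimension $kn$. Put $U=I_k\otimes e_1$ and $V=I_k\otimes v$. If $\|U^HGV\|<\epsilon(kn)^{-c_0}$, then (4.1) shows that $sU_\perp V_\perp^H+G$ has $k$ singular values below this threshold for all large $s$. This event therefore has probability at most $\epsilon^3$.

The entries of $U^HGV$ are the products of $v$ with the first rows of the $k^2$ blocks of $G$. Stack these rows for $k$ independent copies of $G$, pad with zero rows to a power of two $m$, and divide by $m$. ∎

### 4.2 Proof of Theorem 1.1

Put $W(z)=4(A-zB)/\gamma$. We construct $G_1,G_2,G_3$, each of norm at most one, and set $G=(G_1+G_2+G_3)/4$. Then
$$A+\gamma G-zB=\frac\gamma4\big(W(z)+G_1+G_2+G_3\big).$$
Each of the four steps below uses $O(\log n)$ fresh bits and fails with probability at most $1/(4n)$, conditionally on success of the earlier steps. All parameters depend only on $n$. The list $\mathcal G_n$ consists of the outcomes for all values of the bits.

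**Step One: Bound the numerical nullity at every shift.** Take $G_1$ from Theorem 3.1, and put $W_1=W+G_1$ and $\alpha_1=\epsilon n^{-c_0}/10$. By Lemma 4.1 with $C=0$,
$$\nu(W_1(z),\alpha_1)\le k_0\qquad\text{for all }z, \tag{4.2}$$
except with probability $\mathrm{poly}(n)\,\epsilon$. A sufficiently small $\epsilon=1/\mathrm{poly}(n)$ completes the step.

**Step Two: Detect every near-kernel with $m$ test vectors.** Take $C$ from Lemma 4.2 with a new parameter $\epsilon$, and put $\beta=\alpha_1\epsilon n^{-c_1}/4$. Fix $z$. By (4.2), the right singular space of $W_1(z)$ for singular values at most $\alpha_1$ has dimension at most $k_0$. Its unit sphere has a $(\beta/\alpha_1)$-net of size at most $(3\alpha_1/\beta)^{2k_0}$.

If a unit vector $x$ satisfies $\|[W_1(z);C]x\|\le\beta$, then it is within $3\beta/\alpha_1$ of a net point $v$. That point satisfies $\|Cv\|\le4\beta/\alpha_1=\epsilon n^{-c_1}$. So such an $x$ exists with probability at most $\mathrm{poly}(n)\,\epsilon^3$.

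The same argument applies to $W_1^\top$. By Lemma 4.1, a sufficiently small $\epsilon=1/\mathrm{poly}(n)$ gives, with $\alpha_2=\beta/10$,
$$\sigma_{\min}[W_1(z);C]\ge\alpha_2,\qquad \sigma_{\min}[W_1(z)^\top;C]\ge\alpha_2\qquad\text{for all }z. \tag{4.3}$$

**Step Three: Reduce to one test vector.** This is a quantitative form of Heymann's lemma from control theory [14]. Let $\beta\le\alpha_2^2/(24m)$ be a new power of two. Draw $g\in\mathbb C^{m\times m}$ and $a\in\mathbb C^m$ with all real and imaginary parts independent and uniform on $\beta\mathbb Z\cap[0,\frac1{2m})$. Then $\|g\|,\|a\|\le1$. Set
$$G_2=C^\top gC,\qquad d=C^\top a,\qquad W_2=W_1+G_2 .$$

Fix $z$, and suppose that a unit vector $x$ satisfies $\|[W_2(z);d^\top]x\|\le\beta$. By (4.3), $\alpha_2\le\beta+2\|Cx\|$, so $\|Cx\|\ge\alpha_2/3$. Also by (4.3), the vector $[x;gCx]$ is within $\beta/\alpha_2$ of the kernel $\mathcal N$ of $[W_1(z)\ \ C^\top]$. This kernel has dimension $m$ and does not depend on $g$ or $a$.

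Fix an orthonormal basis of $\mathcal N$. After multiplying $x$ by a phase, the first coordinate of the projection of $[x;gCx]$ onto $\mathcal N$ is real. The projection then lies in a fixed ball of radius $2$ and real dimension $2m-1$, which has a $\beta$-net of size $O(\beta^{1-2m})$. Some net point $[x_0;y_0]$ satisfies
$$\|Cx_0\|\ge\alpha_2/4,\qquad \|gCx_0-y_0\|\le4\beta/\alpha_2,\qquad |a^\top Cx_0|\le4\beta/\alpha_2 .$$

Fix a net point that satisfies the first inequality. The other two impose one condition on each of the $m$ rows of $g$ and one on $a$. Each of these $m+1$ independent conditions has probability $O(\beta^2/\alpha_2^4)$. To see this, condition on all entries except the one that multiplies the largest coordinate of $Cx_0$.

Thus $x$ exists with probability at most $\mathrm{poly}(n)\,\beta^{1-2m}\beta^{2m+2}=\mathrm{poly}(n)\,\beta^3$. The same holds for $W_2^\top$. By Lemma 4.1, a sufficiently small $\beta=1/\mathrm{poly}(n)$ gives, with $\alpha=\beta/10$,
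$$\sigma_{\min}[W_2(z);d^\top]\ge\alpha,\qquad \sigma_{\min}[W_2(z)^\top;d^\top]\ge\alpha\qquad\text{for all }z. \tag{4.4}$$

**Step Four: Separate the eigenvalues.** We finish with a rank-one perturbation and Koebe's quarter theorem. The same device appears in [7, Section 2]. Write
$$\det\big(W_2(z)+w\,dd^\top\big)=p_0(z)+w\,p_1(z),\qquad p_1(z)=d^\top\operatorname{adj}(W_2(z))\,d .$$
Since $B$ is invertible, $\deg p_0=n>\deg p_1$. At a zero of $p_0$, (4.4) shows that $W_2(z)$ has nullity one and that its null vectors satisfy $d^\top v\ne0$ and $u^Hd\ne0$. So $p_1$ does not vanish there.

Hence $f=-p_0/p_1$ is a rational map of degree $n$, with at most $2n-2$ critical values. The eigenvalues of $W_2(z)+w\,dd^\top$ are the solutions of $f(z)=w$.

Let $D$ be the least power of two with $D\ge8n^2$, and put $\rho=1/(4D)$. Draw $w$ uniformly from $\{0,1/D,\dots,(D-1)/D\}$, and set $G_3=w\,dd^\top$. Except with probability at most $2n/D\le1/(4n)$, the open disc of radius $\rho$ about $w$ contains neither $f(0)$ nor a critical value.

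On that disc, $f$ has $n$ univalent inverse branches $z_i$ with disjoint images, and $\lambda_i=z_i(w)$. By Koebe's theorem, the image of $z_i$ contains the disc of radius $\rho|z_i'(w)|/4$ about $\lambda_i$. Therefore
$$|\lambda_i-\lambda_k|\ge\rho\,|z_i'(w)|/4\qquad\text{for }k\ne i .$$
Differentiating the eigenvalue equation gives
$$\frac4\gamma\,(u_i^HBv_i)\,z_i'(w)=(u_i^Hd)(d^\top v_i).$$
Since $\|W_2(\lambda_i)v_i\|\le|d^\top v_i|$, (4.4) implies $|d^\top v_i|\ge\alpha/2$. Likewise $|u_i^Hd|\ge\alpha/2$. Combining these bounds,
$$|\lambda_i-\lambda_k|\,|u_i^HBv_i|\ge\gamma\rho\alpha^2/64,$$
which is (1.1) for a suitable $c$.

For the singular value bound, let $\sigma=\sigma_{\min}(W_2(0)+w\,dd^\top)$, attained at the unit vector $x$. We may assume $\sigma\le\alpha^2/12$. By (4.4), $|d^\top x|\ge\alpha/3$, and $[x;w\,d^\top x]$ is within $\sigma/\alpha$ of a null vector $[x_0;y_0]$ of $[W_2(0)\ \ d]$. Then $|d^\top x_0|\ge\alpha/4$.

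The number $w'=y_0/(d^\top x_0)$ makes $W_2(0)+w'dd^\top$ singular, so $w'=f(0)$. Therefore
$$\rho\le|w'-w|\le8\sigma/\alpha^2,$$
and $\sigma\ge1/\mathrm{poly}(n)$. This proves part 1.

**Explicitness.** In Appendix B, each compressor is a power of two times a stack of blocks with exactly one nonzero entry, equal to $\pm1$, in each column. That entry is located by binary polynomial arithmetic on $O(\log n)$-bit strings.

A column of $S_{t,j}$ is thus a sum over the choices of one block at each stage. Such a choice takes $\sum_{\ell\le L}O(\ell)=O(\log n)$ bits to record. Each core is a dyadic combination of $O(1)$ signed permutations, with coefficients from a fixed finite table. Every entry of $G_1$ and $C$ is therefore a sum of polynomially many $O(\log n)$-bit dyadic numbers, which can be enumerated in $O(\log n)$ space. The entries of $G_2$ and $G_3$ follow by $O(1)$ further arithmetic operations. ∎

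### 4.3 Bases for Deflating Subspaces

The divide-and-conquer method of [10] also uses randomness to pass from a projector to a basis of its range. The same list serves this purpose.

**Corollary 4.3.** *Let $P\in\mathbb C^{n\times n}$ be a projector of rank $k\ge1$, possibly oblique. For at least a $1-1/n$ fraction of $G\in\mathcal G_n$, the first $k$ columns of $PG$ form a basis of $\operatorname{range}P$ with condition number at most $n^c\|P\|$.*

*Proof.* Let $P=U_1\Sigma U^H$ be a compact singular value decomposition, and let $V$ be the first $k$ columns of $I$. Since $P$ is a projector, $\Sigma\ge I$.

Apply Theorem 1.1(1) with $A=sU_\perp V_\perp^H$ and $\gamma=1$. Let $s\to\infty$ along a sequence on which the set of successful $G$ is constant. For those $G$, (4.1) gives $\sigma_{\min}(PGV)\ge\sigma_{\min}(U^HGV)\ge n^{-c}$. ∎

## 5 Conclusion

The noise used by provable nonsymmetric eigensolvers can be confined to polynomially many matrices, fixed before the input and the accuracy are known. This determines the randomness needed for oblivious shattering up to a constant factor. It also allows a deterministic algorithm to try every perturbation at once.

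The main open problem is quantitative. We do not know whether an explicit list can have nearly linear length while matching the dependence on $n$ achieved by Gaussian noise.

## Appendix A: Deterministic Parallel Diagonalization

In this appendix, we reduce the nonsymmetric eigenproblem to a single round of well-conditioned linear systems.

**Corollary A.1.** *Let $\|A\|\le1$, and let $\delta\in(0,1)$ be a power of two. A deterministic algorithm computes $V$ and a diagonal matrix $D$ with*
$$\|A-VDV^{-1}\|\le\delta,\qquad \kappa_2(V)\le\mathrm{poly}(n)/\delta .$$
*It uses $O(\log(n/\delta))$ work space and one nonadaptive batch of $\mathrm{poly}(n/\delta)$ inversion queries. Each query is a positive definite $n\times n$ matrix with condition number at most $\mathrm{poly}(n/\delta)$.*

*Consequently, the problem has uniform Boolean circuits of size $\mathrm{poly}(n/\delta)$ and depth $O(\log^2(n/\delta))$. For $\delta\ge1/\mathrm{poly}(n)$, it is in $\mathsf{NC}^2$.*

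*Proof.* At a cost of $\delta/4$, shrink and round $A$ to $O(\log(n/\delta))$ bits per entry, keeping $\|A\|\le1$. Put $\gamma=\delta/4$ and $x=4n^{c+1}/\gamma$. By enlarging $c$, we may assume that $x$ is large. Let $\eta$ be a power of two within a factor of two of $x^{-10}$.

Take a grid of mesh $\eta^2$ in the square $|\operatorname{Re}z|,|\operatorname{Im}z|\le2$. For every $G\in\mathcal G_n$ and every grid point $z$, put $W=A+\gamma G-zI$ and obtain
$$R=\eta^2(W^HW+\eta^2I)^{-1},\qquad R'=\eta^2(WW^H+\eta^2I)^{-1}.$$
These are all the queries. Then do the following for each $G$.

1. Mark $z$ if $\operatorname{tr}R\ge1/2$. Keep the marked points that have no lexicographically earlier marked point within $4x\eta$. They form the diagonal of $D$.
2. At each kept point, normalize longest columns of $R$ and $R'$ to obtain $v$ and $u$. Let $V$ have the columns $v$, and let $Y$ have the rows $u^H/(u^Hv)$.
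3. Accept $G$ if exactly $n$ points were kept, $Y$ is defined, and
$$\|Y\|_F\le2x,\qquad \|YV-I\|_F\le\tfrac12,\qquad \|(A+\gamma G)V-VD\|_F\le\frac{\gamma}{4x}.$$

Return the output for the first accepted $G$. Acceptance implies $\|V^{-1}\|\le4x$, and hence both claimed bounds.

We check that every $G$ satisfying Corollary 1.2(1) is accepted. For such $G$, we have $\kappa_V\le x$ and $\mathrm{gap}\ge1/x$. If $\Delta$ is the distance from $z$ to the spectrum, then
$$\Delta/x\le\sigma_n(W)\le\Delta,\qquad \sigma_{n-1}(W)\ge1/(2x^2).$$
The grid point nearest to each eigenvalue is therefore marked. Conversely, a marked point has $\sigma_n(W)\le2\eta$, so it lies within $2x\eta$ of an eigenvalue. Exactly one point is thus kept for each eigenvalue.

At a kept point, $R$ is within $O(x^4\eta^2)$ of a rank-one matrix of norm at least $1/5$, whose range is spanned by the last right singular vector of $W$. The true eigenvector satisfies $\|Wv_i\|\le2x\eta$. So $v$ agrees with $v_i$, up to phase, to within $O(x^3\eta)$, and the same holds for $u$. All three tests pass with room to spare, even when $u$ and $v$ are rounded to $O(\log(n/\delta))$ bits.

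Apart from the queries, the algorithm is a composition of a constant number of computations in $O(\log(n/\delta))$ space. Logarithmic-space functions and integer matrix inversion are both in $\mathsf{NC}^2$ [8], which gives the circuit bounds. ∎

## Appendix B: Proofs of Lemmas 2.1–2.3

### B.1 The Mixer

We use the following form of relative property (T). It is due to Shalom [20], and the constant is from Kassabov [16, Section 2].

> *Consider a unitary representation of $\mathrm{EL}_2(\mathbb Z[x])\ltimes\mathbb Z[x]^2$ with no nonzero $\mathbb Z[x]^2$-invariant vector. Every unit vector is moved a distance at least $1/15$ by some element of the following set: the elementary matrices with off-diagonal entry $\pm1$ or $\pm x$, and the vectors $\pm e_1,\pm e_2$.*

For $N=1$, take $U=1$. Otherwise write $N=4^h$, and index the coordinates by $\mathcal R^2$, where $\mathcal R=\mathbb F_2[x]/(x^h)$. Let $\langle a,w\rangle$ be the coefficient of $x^{h-1}$ in $a_1w_1+a_2w_2$. This pairing is nondegenerate. Consider eight signed permutations, each an involution:

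- the four permutations of $\mathcal R^2$ by elementary matrices with off-diagonal entry $1$ or $x$;
- the translations by $e_1$ and $e_2$;
- the diagonal sign matrices $w\mapsto(-1)^{\langle a,w\rangle}$ for $a=e_1,e_2$.

They act on $\mathbb C^{N\times N}$ by conjugation, preserving the Frobenius norm. The linear permutations together with all translations give one representation of the group above. Together with all the sign matrices, for $a\in\mathcal R^2$, they give a second one, in which $\mathrm{EL}_2$ acts through the inverse transpose.

Let $\mathcal P_1$ and $\mathcal P_2$ be the orthogonal projections onto the $\mathbb Z[x]^2$-invariant vectors of these representations. The map $\mathcal P_2$ takes the diagonal part of a matrix, and $\mathcal P_1$ averages over translations. So $\mathcal P_1\mathcal P_2Y=0$ for traceless $Y$, and then
$$\|Y\|_F\le\|Y-\mathcal P_1Y\|_F+\|Y-\mathcal P_2Y\|_F .$$
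The kernel of each $\mathcal P_i$ is a subrepresentation to which the quoted theorem applies. Hence one of the eight generators moves $Y$ by at least $\|Y\|_F/30$.

Choose the identity with probability $1/2$ and a uniform generator otherwise. The resulting averaging operator is positive semidefinite. On traceless matrices its norm is at most $1-1/(32\cdot30^2)$. Take $U$ to be a product of $O(\log(1/\lambda))$ independent choices. ∎

### B.2 The Compressor

Put
$$k=\kappa x^{10},\quad d=\kappa x^{30},\quad m=\min(d,x^{37}),\quad d_0=d/m,\quad q=mx^{30},\quad h=2p+2 .$$
Let $f=[\xi_1U_1\ \cdots\ \xi_qU_q]$. Here the $U_a$ are pairwise independent mixers of size $d_0$ with $\lambda=x^{-50}$. The $\xi_a$ are $2h$-wise independent uniform signs, independent of the $U_a$.

Take $h$-wise independent copies $f_1,\dots,f_m$ of $f$, and set
$$F=m^{-1/2}[f_1;\dots;f_m].$$
Then $\|F\|\le\sqrt q\le x^{34}$. Generating the limited independence by random polynomials over binary fields takes $O_p(\log x)$ bits.

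Let $P$ be the orthogonal projector onto $\mathcal X$, with diagonal $d_0\times d_0$ blocks $P_{aa}$, and put $Y=P(f^\top f-I)P$. Then $\mathbb EY=0$. Averaging over the signs and applying Lemma 2.1 gives
$$\mathbb E\|Y\|_F^2\le4\sum_{a<b}\mathbb E\operatorname{tr}\big(U_aP_{aa}U_a^\top\,U_bP_{bb}U_b^\top\big)\le\frac{2k^2}{d_0}+2\lambda qk=\frac{4mk^2}{d}.$$
Here we used $\sum_a\operatorname{tr}P_{aa}\le k$ and $(\sum_a\|P_{aa}\|_F)^2\le qk$.

Set $\theta=2k/\sqrt d$ and $X_a=P(f_a^\top f_a-I)P/m$. Then
$$P(F^\top F-I)P=\sum_{a=1}^mX_a,\qquad \mathbb E\|X_a\|_F^2\le\theta^2/m .$$
Call an index $a$ *large* if $\|X_a\|_F>\theta$. Each index is large with probability at most $1/m$.

*The indices that are not large.* Let $X_a'$ equal $X_a$ if $a$ is not large, and zero otherwise. Since $\mathbb EX_a=0$, we have $\|\mathbb EX'_a\|_F\le\theta/m$. For independent centered variables $W_a$ in a Hilbert space, Rosenthal's inequality [17] states that
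$$\mathbb E\Big\|\sum_aW_a\Big\|^h\le O_h(1)\Big[\Big(\sum_a\mathbb E\|W_a\|^2\Big)^{h/2}+\sum_a\mathbb E\|W_a\|^h\Big].$$
Because $h$ is even, $h$-wise independence suffices. Apply this to $W_a=X_a'-\mathbb EX_a'$, for which $\|W_a\|_F\le2\theta$. We get $\|\sum_aX'_a\|_F\le x\theta$, except with probability $O_h(x^{-h})$. In that case $\sum_aX'_a$ has at most $4x^4\theta^2=16\kappa x^{-6}$ singular values above $1/(2x)$.

*The large indices.* Suppose first that $m=x^{37}$. The $h$-th factorial moment shows that fewer than $x$ indices are large, except with probability at most $(2/x)^h$. Their contribution is then a matrix of rank at most $xd_0=\kappa x^{-6}$ plus a matrix of norm at most $x/m\le1/(2x)$.

Suppose instead that $m=d$. Then $f$ is a row of signs and $\|Y\|_F\le\|Pf^\top\|^2+\sqrt k$. Khintchine's inequality gives $\mathbb E\|Y\|_F^h=O_h(k^h)$. So no index is large, except with probability $O_h(d^{1-h/2})=O_h(x^{-h})$.

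In both cases $\|P(F^\top F-I)P\|_{(17\kappa x^{-6})}\le1/x$, except with probability $O_h(x^{-h})$. For large $x$, this proves the lemma. ∎

### B.3 The Core

We use the Laplacian of a regularized log-determinant, in the spirit of Śniady [21]. Put $\eta=y^{-3}$ and $\lambda=y^{-10}$, and assume $N\ge1/\lambda$. Let $U_1,\dots,U_D$ list the outcomes of the mixer over all values of its bits. Thus $D$ is a power of two, depends only on $y$, and satisfies $D\le y^{O(1)}$.

Fix $Y\in\mathbb C^{N\times N}$. For independent standard complex Gaussians $g_a$, define
$$Z_0=D^{-1/2}\sum_ag_aU_a,\qquad W=Y+Z_0,$$
$$R=\eta^2(W^HW+\eta^2I)^{-1},\qquad R'=\eta^2(WW^H+\eta^2I)^{-1},\qquad \mu=\frac{\operatorname{tr}R}{N}=\frac{\operatorname{tr}R'}N .$$

*Expectation.* The function $\varphi=\log\det(W^HW+\eta^2I)$ has Wirtinger derivatives
$$\bar\partial_a\varphi=\frac{\operatorname{tr}(U_a^\top WR)}{\eta^2\sqrt D},\qquad \partial_a\bar\partial_a\varphi=\frac{\operatorname{tr}(RU_a^\top R'U_a)}{\eta^2D}.$$
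Gaussian integration by parts gives $\mathbb E\,\partial_a\bar\partial_a\varphi=\mathbb E\,\bar g_a\bar\partial_a\varphi$. Sum over $a$ and multiply by $\eta^2$. Use Lemma 2.1 on the left, and use $\|WR\|\le\eta/2$ and $\mathbb E\|Z_0\|_F^2=N$ on the right. The result is
$$N\,\mathbb E\mu^2-\lambda N\le\mathbb E\operatorname{tr}(Z_0^HWR)\le N\eta/2 .$$
Hence $\mathbb E\mu\le y^{-3/2}\le1/(4y)$.

*Concentration.* The Gram matrix $\Gamma_{ab}=\operatorname{tr}(U_a^\top U_b)/D$ satisfies
$$\|\Gamma\|^2\le\|\Gamma\|_F^2=\Big\|\frac1D\sum_aU_a\otimes U_a\Big\|_F^2\le1+\lambda^2N^2 .$$
The last inequality holds because the averaging operator of Lemma 2.1 has one singular value equal to one and all others at most $\lambda$. So $g\mapsto Z_0$ is $\sqrt{2\lambda N}$-Lipschitz into the Frobenius norm.

By Mirsky's inequality for singular values, $\mu$ is a $1/(\eta\sqrt N)$-Lipschitz function of $W$. It is therefore $\sqrt2\,y^{-2}$-Lipschitz in $g$. Gaussian concentration gives $\mu\le1/(2y)$, except with probability at most $e^{-y^2/32}$. In that case
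$$\nu(W,\eta)\le2N\mu\le N/y .$$

*Discretization.* Truncating and quantizing the $g_a$ gives dyadic variables $g'_a$ with $|g_a'|\le y$, generated from $O_y(1)$ bits. They can be coupled so that $\max_a|g_a-g'_a|\le\eta/(2\sqrt D)$, except with probability at most $e^{-y}/2$. Put
$$Z=\frac1{yD}\sum_ag'_aU_a ,$$
so that $\|Z\|\le1$. Applying the preceding bound to $y\sqrt D\,Y$ gives
$$\mathbb P\Big[\nu\Big(Y+Z,\ \frac{\eta}{2y\sqrt D}\Big)>N/y\Big]\le e^{-y}.$$
The threshold is at least $y^{-C_0}$ for an absolute integer $C_0\ge10$.

Taking $Y=\Theta^{-1}$ proves the lemma for invertible $\Theta$. For each of the finitely many values of $Z$, the event in the lemma is an open condition on $\Theta$. The bound therefore extends to singular $\Theta$ by approximation. ∎
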